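\documentclass[12pt,letterpaper,bibliography=totoc]{scrartcl}

\usepackage{amsmath,amsthm,amssymb,mathtools,esint,microtype}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[totalwidth=420pt,totalheight=590pt]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\QT}{\mathcal{QT}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
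\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\ddb}{\ii\partial\bar\partial}
\newcommand{\eps}{\varepsilon}

\title{On the Characterization of Hitchin Metrics among Ricci-Flat K\"ahler Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\M$ be the twisted $SL_2(\C)$ character variety of a closed oriented
surface of genus $g\geq2$. Every complex structure on the surface equips $\M$
with a complete Ricci-flat K\"ahler metric, the Hitchin metric, whose potential
is comparable to $(\log|x|)^2$ in an affine embedding. We prove the converse.
Every complete Ricci-flat K\"ahler metric on $\M$ with such a potential is, up
to scale, the Hitchin metric of a unique point of Teichm\"uller space. In
particular, it is hyperk\"ahler. The potential converges at infinity to a
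solution of a real Monge--Amp\`ere equation on the space of measured
foliations. We show that the gradient graph of a homogeneous limit is a fiber
of the cotangent bundle of Teichm\"uller space, and this recovers the Riemann
surface.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The self-duality equations attach a complete hyperk\"ahler manifold to a compact
Riemann surface \cite{Hitchin}. In one complex structure this manifold is a
moduli space of Higgs bundles. In another it is the character variety
\cite{Donaldson}, which depends only on the underlying topological surface. A
single affine variety thus carries a family of complete Ricci-flat K\"ahler
metrics indexed by Teichm\"uller space.

The asymptotics of these metrics over the regular part of the Hitchin base were
determined in \cite{MSWW,Mochizuki}, and Cao \cite{Cao} computed their volume
growth in rank two and odd degree. In these works the Riemann surface is given.
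This paper asks which complete Ricci-flat K\"ahler metrics the character
variety carries, with no Riemann surface given in advance. Under a growth
condition on the potential, we show that Hitchin's construction produces all of
them.

Throughout, $S$ is a closed oriented surface of genus $g\geq2$, $\T$ is its
Teichm\"uller space, and
$$
k:=3g-3,\qquad n:=2k.
$$

\begin{definition}
The twisted character variety is
$$
\M:=\Bigl\{(A_j,B_j)\in SL_2(\C)^{2g}:\ \prod_{j=1}^g[A_j,B_j]=-1\Bigr\}
\Big/SL_2(\C).
$$
It is a smooth connected affine variety of dimension $n$. We write $\Omega$ for
Goldman's algebraic symplectic form, normalized in Lemma~\ref{lem:tube}, and
$\dd V$ for the measure $|\Omega^k\wedge\overline\Omega{}^k|$. A free homotopy
class $\gamma$ of closed curves on $S$ defines a regular function $\tr\gamma$
up to sign. Fix a closed embedding $\M\subset\C^N$ and set
$$
\rho(x):=\log(3+|x|),\qquad D_R:=\{\rho\leq R\}.
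$$
Another embedding gives a comparable function $\rho$.
\end{definition}

\begin{definition}
For $X\in\T$, Hitchin's correspondence identifies $\M$ with the moduli space of
stable trace-free rank-two Higgs bundles $(E,\Phi)$ on $X$ with fixed
determinant of odd degree. Let $Q(X):=H^0(X,K_X^2)$, with its $L^1$ norm. We set
$$
H_X:=\tfrac12\|\Phi\|_{L^2}^2,\qquad
h_X:=-4\det\Phi\in Q(X),\qquad
\omega_X:=\ddb H_X,
$$
where the $L^2$ norm is normalized as in \cite{Cao} and $\partial$ refers to
the complex structure of $\M$. The form $\omega_X$ is the K\"ahler form of a
fixed multiple of the Hitchin metric. This metric is complete and
hyperk\"ahler, and its holomorphic symplectic form is a fixed multiple of
$\Omega$ \cite{Hitchin}.
\end{definition}

\begin{definition}
A K\"ahler metric $\omega$ on $\M$ is \emph{tame} if it is complete and
Ricci-flat, and $\omega=\ddb\varphi$ for a smooth function satisfying
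\begin{equation}\label{eq:growth}
C^{-1}\rho^2\leq\varphi\leq C\rho^2
\end{equation}
for some $C>0$. We call $\varphi$ a tame potential.
\end{definition}

The Hitchin metrics are tame, with potentials $1+H_X$; see (H2) below.

\begin{theorem}\label{thm:main}
Let $\omega=\ddb\varphi$ be a tame metric on $\M$. There are a unique point
$X\in\T$ and a unique $c>0$ such that
$$
\omega=c\,\omega_X.
$$
Moreover, $\varphi-cH_X$ is constant.
\end{theorem}

No symmetry, holonomy reduction, curvature bound or bi-Lipschitz comparison
with a model is assumed. The hyperk\"ahler structure, the circle action and the
Hitchin fibration all follow from \eqref{eq:growth}. So does the asymptotic
formula of \cite{Cao} for the volume of balls. The theorem also reconstructs
Teichm\"uller space from the affine variety alone.

\begin{corollary}\label{cor:teich}
The set of tame metrics modulo scaling, with the distance
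$$
\frac14\log\Bigl(\limsup_{\rho\to\infty}\frac{\varphi}{\varphi'}\cdot
\limsup_{\rho\to\infty}\frac{\varphi'}{\varphi}\Bigr),
$$
is isometric to $\T$ with the Teichm\"uller metric.
\end{corollary}

\begin{remark}
Some growth condition is necessary. The substitution
$B_1\mapsto B_1\exp(A_1-A_1^{-1})$ defines a holomorphic automorphism $f$ of
$\M$ that is not algebraic. Hence $\rho\circ f$ is not bounded by a multiple of
$\rho$, and the complete Ricci-flat metric $f^*\omega_X$ is not tame, by
Lemmas~\ref{lem:distance} and~\ref{lem:goldman}. We do not treat higher rank or
nonzero K\"ahler classes.
\end{remark}

Theorem~\ref{thm:main} is a nonabelian counterpart of the
J\"orgens--Calabi--Pogorelov theorem, which classifies the torus-invariant
exact Calabi--Yau metrics on $(\C^*)^n$ with the standard volume form. On
$\C^n$, the Liouville theorem for potentials of quadratic growth is due to
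Li--Sheng \cite{LiSheng} for complete metrics and to Chu--Liu \cite{ChuLiu} in
general. Hein \cite{Hein} and Klemmensen \cite{Klemmensen} treat products and
cones under a bi-Lipschitz hypothesis, and Sz\'ekelyhidi \cite{Szekelyhidi}
proves a uniqueness theorem with prescribed tangent cone. In our setting the
metric collapses at infinity, its singular fibers are not located in advance,
and the solutions have nontrivial moduli.

The proof has four steps. First, the volume growth of \cite{Cao} gives mean
value inequalities for every tame metric and shows that $\Omega$ is bounded.
Second, logarithms of traces provide coordinates in which $\varphi$ converges to
a convex function $v$ on the space of measured foliations. With the
intersection number as pairing, the gradient of $v$ is a set of pairs of
foliations, and we prove that $v$ solves the real Monge--Amp\`ere equation
wherever the pair comes from a quadratic differential with simple zeros. This
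step follows Yang Li's use of distinguished bases and optimal transport in the
metric SYZ problem \cite{YangLi}. Third, a monotonicity formula of
Collins--Tong type \cite{CollinsTong} gives a homogeneous limit. Its gradient
graph is complex along certain leaves, and the boundedness of Teichm\"uller
space forces it to lie over a single Riemann surface $X$. Finally, an
improvement of flatness, in the spirit of \cite{Szekelyhidi}, shows that
$\varphi$ equals a Hitchin potential exactly.

\subsection{Standard facts on the Hitchin system}

Let $\Delta_X\subset Q(X)$ be the hypersurface of differentials that do not
have only simple zeros. Let $\MF$ be the space of measured foliations and $i$
the intersection number. The vertical and horizontal foliations of a quadratic
differential $q$ are denoted by $\lambda(q)$ and $\mu(q)$, and we put
$\lambda_X:=\lambda\circ h_X$. A closed curve is \emph{$q$-transverse} if it
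avoids the zeros of $q$ and is transverse to the vertical foliation. We write
$f\asymp f'$ if $f/f'$ lies between two positive constants.

\begin{enumerate}[(H1)]
\item The map $h_X$ is proper and surjective. Over $Q(X)\setminus\Delta_X$ it is
a fiber bundle with connected fibers, and $h_X^{-1}(\Delta_X)$ has measure zero
\cite{Hitchin}. Scaling $\Phi$ by $t>0$ multiplies $h_X$ by $t^2$ and $\dd V$
by $t^n$. For large $R$ one has $\Vol(D_R)\asymp R^n$
\cite[Theorem~1.5 and Section~2.2]{Cao}.

\item One has $1+H_X\asymp1+\|h_X\|\asymp\rho^2$, locally uniformly in $X$
\cite{Simpson,DDW98}. If $R_j\to\infty$ and $h_X(x_j)/R_j^2\to q\notin\Delta_X$,
then $H_X(x_j)/R_j^2\to\|q\|$ \cite[Section~2.7]{Cao}.

\item If $R_j\to\infty$ and $h_X(x_j)/R_j^2\to q\neq0$, then
$$
\limsup_{j\to\infty}R_j^{-1}\log|\tr\gamma(x_j)|\leq i(\gamma,\lambda(q))
$$
for every closed curve $\gamma$. If $\gamma$ is $q$-transverse, the limit exists
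and equals $i(\gamma,\lambda(q))=\int_\gamma|\Rea\sqrt q|$.

\item In a coordinate ball of $\T$, the differential of $X\mapsto H_X(x)$ is a
fixed nonzero multiple of $\Rea\langle\,\cdot\,,h_X(x)\rangle$, and its Hessian
is bounded by $CH_X(x)$, uniformly in $x$.
\end{enumerate}

We recall the origin of the last two statements. The function $H_X(x)$ is a
fixed multiple of the energy of the equivariant harmonic map to hyperbolic
three-space, and $h_X(x)$ is a fixed multiple of its Hopf differential. After
rescaling, these maps subconverge, together with their translation lengths, to
a harmonic map into an $\R$-tree \cite{DDW98}. Near a point where $q\neq0$, the
limit is a primitive of $2\Rea\sqrt q$ followed by an isometric embedding of an
interval \cite[Proposition~2.4 and Lemma~3.2]{DDW00}. A $q$-transverse curve is
therefore sent to an axis, which gives (H3). In (H4), the first variation
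formula and the upper bound on the Hessian follow by using a fixed map as a
competitor. The lower bound follows from the upper bound, because the energy is
plurisubharmonic on $\T$ \cite{Toledo}; see \cite{Tosic} for the equivariant
setting.

\subsection{Measured foliations and period coordinates}

Let $\QT=T^*\T$ be the bundle of quadratic differentials. Its \emph{principal
stratum} consists of the differentials with only simple zeros. A pair
$(\lambda,\mu)$ \emph{fills} if $i(\nu,\lambda)+i(\nu,\mu)>0$ for all nonzero
$\nu\in\MF$. If $i(\lambda,\mu)>0$ and the pair does not fill, then some simple
closed curve has zero intersection with both foliations.

\begin{enumerate}[(F1)]
\item The map $q\mapsto(\lambda(q),\mu(q))$ is a homeomorphism from the nonzero
differentials onto the filling pairs, and $\|q\|=i(\lambda(q),\mu(q))$
\cite{GM}. We denote its inverse by $q(\lambda,\mu)$. The map
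$\lambda:Q(X)\to\MF$ is a homeomorphism \cite{HM}, and
$\Ext_X(\lambda(q)):=\|q\|$. Kerckhoff's formula \cite{Kerckhoff} reads
$\sup\Ext_Y/\Ext_X=\e^{2d_\T(X,Y)}$. In particular, $\Ext_X$ and $\Ext_Y$ are
proportional only if $X=Y$. We let $|\lambda|^2$ be the extremal length on one
fixed surface.

\item Let $q_0\in Q(X)$ be principal, with spectral double cover $\Sigma$. Put
$$
W:=H^1(\Sigma;\R)^-,\qquad \eps(a,b):=\tfrac12\int_\Sigma a\wedge b.
$$
The periods $[\sqrt q]=a+\ii b$ are holomorphic coordinates near $q_0$. A
\emph{period chart} is a small product $U\times V$ of balls around $q_0$ on
which one triangulation by saddle connections persists. Two differentials with
the same $a$ are related by a piecewise affine map preserving $\Rea\sqrt q$.
Thus $\lambda=\lambda(a)$, and similarly $\mu=\mu(b)$. These are open embeddings
into $\MF$, and
$$
i(\lambda(a),\mu(b))=\eps(a,b).
$$
They carry the Lebesgue measure of $\eps$ to a fixed multiple $m$ of Thurston
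measure. We take $U$ so small that $\lambda(a)$, for $a\in\overline U$, is
realized on $X$ by a differential in a slightly larger such chart.

\item A foliation $\mu$ is \emph{maximal} if it has only three-pronged
singularities and no saddle connections. Almost every foliation is maximal. If
$\mu$ is maximal, every $\lambda$ with $i(\lambda,\mu)>0$ fills with $\mu$, and
$q(\lambda,\mu)$ is principal. The real parts of the periods identify the set of
these $\lambda$ with a convex cone \cite{Bonahon,Mirzakhani}; see also
\cite[Section~2.1]{CF}. Hence any two of them are joined by a path along which
$a$ is affine in every period chart.
\end{enumerate}

By (F3), the sets $\lambda(U)$ cover $\MF\setminus\{0\}$. Determinants on $W$
are taken in a symplectic basis, and $W$ is identified with its dual by
$b\mapsto\eps(\cdot,b)$.

\section{Radial geometry of tame metrics}

\subsection{Distance and mean value inequalities}

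\begin{lemma}\label{lem:distance}
Let $\omega$ be tame, and suppose that its volume form is a constant multiple of
$\dd V$. For a fixed $p\in\M$, one has $1+d_\omega(p,\cdot)\asymp\rho$.
Moreover, if $R$ is large, $0<\delta\leq1$, and $\Delta_\omega f\geq-KR^{-2}$
with $K\geq0$, then
\begin{equation}\label{eq:mean}
\sup_{D_R}f\leq C\delta^{-2n}\fint_{D_{CR}}f^+\,\dd V+CK\delta^2.
\end{equation}
For $\omega=\omega_X$, the constants are locally uniform in $X$.
\end{lemma}

\begin{proof}
Write $r=d_\omega(p,\cdot)$. Since $\Delta\varphi$ is a positive constant
$\kappa$, the function $\varphi+\kappa t$ is a positive solution of the heat
equation. The Li--Yau inequality \cite{LiYau} at time $t=\varphi(x)$ gives
$|\nabla\varphi|^2\leq C\varphi$. Thus $\sqrt\varphi$ is Lipschitz. It follows
that $\rho\leq C(1+r)$ and that $B(x,1)\subset D_{C\rho(x)}$.

For the opposite inequality, choose generic linear coordinates on $\C^N$. Every
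coordinate projection $\pi:\M\to\C^n$ is then finite and satisfies
$|x|\leq C(1+|\pi(x)|)$. Let $\Psi$ and $F$ be the sums of $\varphi$ and $r$
over the fibers of $\pi$. The function $\Psi$ is plurisubharmonic, and
$0\leq\Psi\leq C\log^2(3+|z|)$. Off the branch locus,
$\ii\partial F\wedge\bar\partial F\leq C\ddb\Psi$.

Restrict to a complex line through the origin that is not contained in the
branch locus. Jensen's formula between the radii $\e^R$ and $\e^{2R}$ bounds
the mass of $\ddb\Psi$ on the disk of radius $\e^R$ by $CR$. Hence $F$ has
Dirichlet integral at most $CR$ on this disk. Since $F$ is bounded on the unit
disk, the Cauchy--Schwarz inequality bounds its mean on each circle of radius at
most $\e^R$ by $CR$. Trudinger's inequality now shows that, for $s\geq CR$, the
part of the disk where $F\geq s$ has area at most $\exp(CR-cs^2/R)$.

Integrate over the lines and sum over the projections $\pi$. The Euclidean
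volume form of $\M$ is the sum of the pullbacks of Lebesgue measure, and $\dd V$
is at most $\e^{CR}$ times this form on $D_R$. Therefore
$$
\Vol\bigl(D_R\cap\{r\geq s\}\bigr)\leq\exp(CR-cs^2/R)\qquad(s\geq CR).
$$
If $r(x)=s+1$, the Bishop--Gromov inequality gives
$\Vol B(x,1)\geq c(s+2)^{-2n}$. Taking $R=C\rho(x)$, we find that either
$s\leq CR$ or $cs^2/R\leq CR+C\log(s+2)$. In both cases $s\leq C\rho(x)$.

By (H1) and Bishop--Gromov, $\Vol B(x,\delta R)\geq c\delta^{2n}R^n$ for
$x\in D_R$, and this ball lies in $D_{CR}$. Inequality \eqref{eq:mean} is the
mean value inequality for subharmonic functions under nonnegative Ricci
curvature \cite{LiSchoen}, applied to $f+KR^{-2}t^2/2$ on $\M\times\R$.
\end{proof}

\subsection{The volume form and the Goldman form}

\begin{lemma}\label{lem:goldman}
The volume form of a tame metric $\omega$ is a constant multiple of $\dd V$. The
function $|\Omega|_\omega^2$ is bounded, and its mean on $D_R$ converges to its
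supremum as $R\to\infty$.
\end{lemma}

\begin{proof}
Fix $X$, and choose $K$ with $K(1+H_X)\geq2\varphi$. For a suitable $C'$, the
set $\{K(1+H_X)<\varphi+C'R^2\}$ contains $D_R$ and lies in $D_{CR}$. Let $T$ be
either $1$ or $\Omega\wedge\overline\Omega$, of bidimension $(l,l)$. The
comparison principle on this set gives
\begin{equation}\label{eq:mass}
\int_{D_R}\omega^l\wedge T\leq K^l\int_{D_{CR}}\omega_X^l\wedge T\leq CR^n,
\end{equation}
where the last step uses (H1) and the fact that $\Omega$ is parallel for
$\omega_X$.

Both metrics are Ricci-flat, so $\omega^n=\e^f\omega_X^n$ with $f$
pluriharmonic. By \eqref{eq:mass} and \eqref{eq:mean} for $\omega_X$, the
subharmonic function $\e^f$ is bounded. Yau's Liouville theorem shows that $f$
is constant. Lemma~\ref{lem:distance} now applies to $\omega$.

The Bochner formula shows that $|\Omega|_\omega^2$ is subharmonic. By
\eqref{eq:mass} its means on $D_R$ are bounded, so it is bounded by
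\eqref{eq:mean}. Under nonnegative Ricci curvature, the mean of a bounded
subharmonic function on large balls converges to its supremum \cite{PeterLi}.
The sets $D_R$ are comparable with balls, which proves the last assertion.
\end{proof}

\section{Trace coordinates and limits at infinity}

\subsection{Logarithms of traces as coordinates}

Fix a period chart $U\times V$ centered on $X$. If $b\in V$ is rational, the
horizontal foliation is a union of cylinders. Thus $\mu(b)=\sum m_s\gamma_s$
with positive rational weights, and we define the plurisubharmonic function
$$
\ell_b:=\sum m_s\log|\tr\gamma_s|.
$$

\begin{lemma}\label{lem:tube}
The form $\Omega$ can be normalized, independently of the chart, so that the
following holds. For every ball $U'\Subset U$ and all large $R$, there are an
open set $T_R\subset\M$ and a biholomorphism
$$
z:T_R\longrightarrow(RU'+\ii W)/\ii\Lambda_R,
$$
where the lattices $\Lambda_R\subset W$ belong to a finite set. Put
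$a:=\Rea z/R$. As $R\to\infty$, uniformly on $T_R$:
\begin{enumerate}[(i)]
\item the distance between $\lambda_X/R$ and $\lambda(a)$ tends to zero;
\item $\ell_b/R-\eps(a,b)\to0$ for each rational $b\in V$;
\item the coefficients of $\Omega$ in the coordinates $z$ converge to those of
$\eps$.
\end{enumerate}
For each compact $U''\subset U'$, the set $T_R$ eventually contains all $x$ with
$\lambda_X(x)/R\in\lambda(U'')$.
\end{lemma}

\begin{proof}
Let $N_R$ be the set where $\lambda_X/R=\lambda(a_R)$ with $a_R\in U$. The core
curves $\gamma_s$ are transverse to the vertical foliation. The piecewise affine
maps in (F2) carry them to transverse curves for each differential on $X$ whose
vertical foliation lies in $\lambda(\overline U)$. By (H3) and compactness,
$\ell_b/R-\eps(a_R,b)\to0$ uniformly on $N_R$.

Choose a rational basis $b_1,\dots,b_n\in V$ of $W$. Define $z$ on $N_R$ by
requiring $\eps(z,b_j)=\sum m_s\log\tr\gamma_s$, where the sum represents
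$\mu(b_j)$. This is a holomorphic map to $(W\otimes\C)/\ii\Lambda$ for a fixed
lattice $\Lambda$, and $\Rea z/R-a_R\to0$.

Let $\alpha,\beta$ be $q$-transverse curves in general position. Goldman's
formula \cite{Goldman} states that
$$
\{\tr\alpha,\tr\beta\}
=\kappa\sum_{y\in\alpha\cap\beta}\operatorname{sgn}(y)
\bigl(\tr(\alpha_y\beta_y)-\tr(\alpha_y\beta_y^{-1})\bigr),
\qquad\kappa\neq0.
$$
Each summand is independent of the orientations. At $y$, orient both curves so
that one branch of $\Rea\sqrt q$ is positive on them. The loop
$\alpha_y\beta_y^{-1}$ then backtracks, and a vertical shortcut shows that its
intersection with $\lambda(q)$ is less than $i(\alpha,\lambda(q))+i(\beta,\lambda(q))$.
By (H3), its trace is negligible compared with $\tr\alpha\,\tr\beta$. The
identity $\tr(\alpha\beta)+\tr(\alpha\beta^{-1})=\tr\alpha\,\tr\beta$ gives
$$
\{\log\tr\alpha,\log\tr\beta\}\longrightarrow\kappa\sum_y\operatorname{sgn}(y).
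$$
The sum is half the intersection number of the preimages in $\Sigma$, oriented
by $\Rea\sqrt q$. The oriented preimage of $\mu(b)$ is Poincar\'e dual to $b$.
Hence $\{\eps(z,b_j),\eps(z,b_l)\}$ converges uniformly to a universal nonzero
multiple of $\eps(b_j,b_l)$. This proves (iii) after normalizing $\Omega$, and
shows that $z$ is a local biholomorphism.

Let $T_R\subset N_R$ be the set where $\Rea z/R\in U'$. Since $h_X$ is proper,
$z:T_R\to(RU'+\ii W)/\ii\Lambda$ is a finite covering. For a small concentric
ball $U''$, the set $\{a_R\in U''\}$ is nonempty and connected by (H1). It lies
in $T_R$ and meets every component of $T_R$. Thus $T_R$ is connected and
corresponds to a sublattice $\Lambda_R\subset\Lambda$. Its index is bounded, by
(iii) and $\Vol(T_R)\leq CR^n$.
\end{proof}

We call $T_R$ a \emph{tube}. Let $\nu_R:=R^{-n}\dd V$. By (H1), the image of
$\nu_R$ under $\lambda_X/R$ does not depend on $R$. By Lemma~\ref{lem:tube}, it
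is equivalent to Thurston measure.

\begin{lemma}\label{lem:independent}
If $\lambda_X(x_j)/R_j$ converges to a maximal foliation $\lambda$, then
$$
R_j^{-1}\log^+|\tr\gamma(x_j)|\longrightarrow i(\gamma,\lambda)
$$
for every $\gamma$. For $X,Y\in\T$ and $L>0$, the distance between $\lambda_X/R$
and $\lambda_Y/R$ tends to zero in $\nu_R$-measure on $D_{LR}$.
\end{lemma}

\begin{proof}
The flat geodesic representing $\gamma$ has no vertical segment. At a zero, it
enters and leaves through two different sectors among the three bounded by
vertical rays. These sectors are adjacent, so the geodesic can be pushed off the
zero to a transverse curve. The first assertion follows from (H3).

Consider a weak limit of the images of $\nu_R|_{D_{LR}}$ under
$(\lambda_X/R,\lambda_Y/R)$. Both marginals give full measure to the maximal
foliations. By the first assertion, a pair of maximal foliations in the support
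has equal intersection numbers with all curves. The limit is therefore supported
on the diagonal.
\end{proof}

\subsection{Limits of plurisubharmonic functions}

\begin{definition}
Given $R_j\to\infty$, functions $f_j$ on $\M$ \emph{converge to $v:\MF\to\R$} if
$$
\int_{D_{LR_j}}\bigl|f_j-v(\lambda_X/R_j)\bigr|\,\dd\nu_{R_j}\longrightarrow0
\qquad\text{for every }L>0.
$$
We use this only for locally bounded $v$ that are continuous away from $0$. By
Lemma~\ref{lem:independent}, the condition is then independent of $X$.
\end{definition}

\begin{lemma}\label{lem:compact}
Let $f_j$ be plurisubharmonic and uniformly bounded on $D_{LR_j}$ for each $L$.
A subsequence converges to a function $v$ that is convex in the coordinate $a$
of every period chart. On each tube, the averages of $f_j$ over the tori
$\{a=\text{const}\}$ converge locally uniformly to $v$.
\end{lemma}

\begin{proof}
On a tube, the torus averages are bounded convex functions of $a$, so they
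subconverge. The Caccioppoli inequality for the Euclidean Laplacian bounds the
mean of $|\nabla_zf_j|^2$ on a smaller tube by $CR_j^{-2}$. The Poincar\'e
inequality on the tori shows that $f_j$ minus its average tends to zero in
$L^1(\nu_{R_j})$.

Apply this to countably many charts that cover $\MF\setminus\{0\}$ and include a
cover of $Q(X)\setminus\Delta_X$. By Lemma~\ref{lem:independent}, the limits
agree on overlaps, and by (H1) the sequence converges to the resulting function.
The same lemma identifies every subsequential limit in any other chart with $v$.
\end{proof}

In particular, $i(\gamma,\cdot)$ is convex in every period chart, being the
limit of $R^{-1}\log^+|\tr\gamma|$.

\section{The real Monge--Amp\`ere equation on measured foliations}

Let $\omega=\ddb\varphi$ be tame. On a tube, let $A$ be the Hermitian form
$2(\varphi_{z_j\bar z_l})$ on $W\otimes\C$. By Lemmas~\ref{lem:goldman}
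and~\ref{lem:tube}, we may rescale $\omega$ so that
\begin{equation}\label{eq:normalized}
\det A\longrightarrow1\quad\text{uniformly on every tube}.
\end{equation}
We then call $\omega$ \emph{normalized}, and assume this from now on. All
normalized metrics have the same volume form. Since $|\Omega|_\omega$ is bounded
and $|\Omega^k|_\omega$ is constant, there is $K$ such that
\begin{equation}\label{eq:omega-bound}
|\Omega(\xi,\eta)|\leq K|\xi|_A|\eta|_A,\qquad
|\Omega^{-1}(\alpha,\beta)|\leq K|\alpha|_A|\beta|_A
\end{equation}
for vectors $\xi,\eta$ and covectors $\alpha,\beta$.

\begin{definition}
Let $\V$ be the set of limits of $\varphi/(2R_j^2)$ along sequences
$R_j\to\infty$. For $v\in\V$, set
$$
v^*(\mu):=\max_\lambda\bigl(i(\lambda,\mu)-v(\lambda)\bigr),\qquad
\Gamma:=\{(\lambda,\mu):v(\lambda)+v^*(\mu)=i(\lambda,\mu)\}.
$$
Let $\Gamma^\circ\subset\Gamma$ consist of the filling pairs with
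$q(\lambda,\mu)$ principal. On $\Gamma$ we put $\A:=i(\lambda,\mu)$.
\end{definition}

By \eqref{eq:growth} and (H2), one has $v\asymp|\lambda|^2$ and
$v^*\asymp|\mu|^2$, uniformly in $v\in\V$. Hence
\begin{equation}\label{eq:comparable}
\A\asymp|\lambda|^2\asymp|\mu|^2\quad\text{on }\Gamma.
\end{equation}
The set $\V$ is nonempty and invariant under $v\mapsto t^{-2}v(t\,\cdot)$. It is
compact for locally uniform convergence, by convexity and a diagonal argument.

\subsection{Strict convexity}

For a convex function $w$ on an open subset of $W$, consider the inequalities
\begin{equation}\label{eq:subsolution}
\det D^2w\geq1,\qquad
D^2w(\xi,\xi)+D^2w(\eta,\eta)\geq\frac2K|\eps(\xi,\eta)|\quad(\xi,\eta\in W).
\end{equation}
The first is equivalent to $\tr(BD^2w)\geq n$ for all positive $B$ of
determinant one. Both are thus families of linear inequalities, and they hold in
the sense of distributions if and only if they hold almost everywhere. The torus
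average of $A$ is the Hessian of the torus average of $\varphi/(2R^2)$. By
\eqref{eq:normalized} and \eqref{eq:omega-bound}, every $v\in\V$ satisfies
\eqref{eq:subsolution} in every period chart.

\begin{lemma}\label{lem:strict}
A convex function satisfying \eqref{eq:subsolution} is strictly convex.
\end{lemma}

\begin{proof}
Otherwise, after a translation and subtraction of an affine function, we may
assume that $w\geq0$ and $w(s\xi)=0$ for $|s|\leq1$. Choose $\eta$ with
$\eps(\xi,\eta)\neq0$, and put $u(s,r)=w(s\xi+r\eta)$. Mollifying $w$ shows that
$tu_{ss}+t^{-1}u_{rr}\geq c>0$ in the sense of distributions, for every $t>0$.

Test this against $\chi_1(s)\chi_2(r/h)$, where $\chi_1,\chi_2\geq0$ are
supported in $(-1,1)$ and $(1,2)$. Since $0\leq u\leq Ch$ on the support, the
term $u_{ss}$ contributes $O(h^2)$. The locally finite measure $u_{rr}$
contributes $o(1)$ as $h\to0$. Taking $t=\delta/h$ gives
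$C\delta h+o(h)/\delta\geq c'h$, which is false for small $\delta$.
\end{proof}

\subsection{Regularity of the gradient graph}

\begin{proposition}\label{prop:regular}
Near each of its points, $\Gamma^\circ$ is the graph $b=\nabla v(a)$ in a period
chart. There $v$ is smooth, $\det D^2v=1$, and $v^*$ is the Legendre transform
of $v$. The projection $\Gamma^\circ\to\MF$, $(\lambda,\mu)\mapsto\mu$, is an
open embedding whose image contains all maximal foliations.
\end{proposition}

\begin{proof}
Let $\mu$ be maximal. By (F3) and Lemma~\ref{lem:strict}, the function
$v-i(\cdot,\mu)$ is strictly convex on the convex cone $\{i(\cdot,\mu)>0\}$. Its
minimum on $\MF$ is negative, so is attained in this cone. The minimizer is
therefore unique, it gives a point of $\Gamma^\circ$, and every local minimizer
in the cone is the global one.

Let $(a_0,b_0)\in\Gamma^\circ$ be the center of a period chart. For $b$ near
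$b_0$, the strictly convex function $v-\eps(\cdot,b)$ has a unique minimizer
$a(b)$ in $U$, depending continuously on $b$. It is a global minimizer when
$\mu(b)$ is maximal, hence for all $b$ near $b_0$, by density. Thus $\Gamma$ is
locally the graph $a=a(b)$, and $v^*$ is the local Legendre transform of $v$.
The projection to $\mu$ is a local homeomorphism that is injective over a dense
set, so it is injective.

We claim that $v^*$ satisfies \eqref{eq:subsolution} near $b_0$. Let $R=R_j$ run
through the sequence defining $v$. For rational $b\in V$, put
$$
f_j:=\ell_b/R-\varphi/(2R^2)-v^*(\mu(b)).
$$
By Lemma~\ref{lem:independent} and the definition of $v^*$, the mean of $f_j^+$
on $D_{LR}$ tends to zero for each $L$. Also $\Delta_\omega f_j\geq-CR^{-2}$.
Apply \eqref{eq:mean}, and let first $j\to\infty$ and then $\delta\to0$. With
Lemma~\ref{lem:tube}(ii), we obtain
\begin{equation}\label{eq:barrier}
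\varphi/(2R^2)\geq\eps(a,b)-v^*(b)-o(1)\quad\text{uniformly on }T_R.
\end{equation}
By continuity, this holds uniformly for $b$ in a compact subset of $V$.

Suppose that a strictly convex quadratic polynomial $P$ touches $v^*$ from above
at $b_1$ near $b_0$. Put $a_1=a(b_1)=\nabla P(b_1)$, and let $P^*$ be the
Legendre transform of $P$. By \eqref{eq:barrier},
$\varphi/(2R^2)\geq P^*(a)-o(1)$ for $a$ in a fixed neighborhood of $a_1$. The
average of $\varphi/(2R^2)$ over the torus $a=a_1$ converges to
$v(a_1)=P^*(a_1)$. For $\delta>0$ and large $j$, the function
$$
\varphi/(2R^2)-P^*(a)+\delta|a-a_1|^2
$$
therefore has an interior local minimum. At this point
$A\geq(D^2P)^{-1}-2\delta\,\mathrm{Id}$. Use \eqref{eq:normalized} and the
second inequality in \eqref{eq:omega-bound}, and let $j\to\infty$ and
$\delta\to0$. It follows that $P$ satisfies \eqref{eq:subsolution}. Since $v^*$
has a second-order expansion almost everywhere, the claim follows.

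By Lemma~\ref{lem:strict}, $v^*$ is strictly convex. Hence $\nabla v$ and
$\nabla v^*$ are mutually inverse local homeomorphisms. Neither decreases
Lebesgue measure, by \eqref{eq:subsolution}, so both preserve it. Thus $v$ is a
strictly convex Alexandrov solution of $\det D^2v=1$. Such solutions are smooth
\cite{Caffarelli}.
\end{proof}

We give $\Gamma^\circ$ the Riemannian metric $G:=D^2v$. Its volume form is the
measure $m$, in either of the coordinates $a$ and $b$. Write $J:=\dd b/\dd a$,
so that $G=\eps(\cdot,J\cdot)$.

\subsection{Convergence of the metric and splitting}

\begin{lemma}\label{lem:strong}
Consider normalized tame potentials $\varphi_j$ such that $\varphi_j/(2R_j^2)$
converges in $L^1(\nu_{R_j})$ on a tube to a smooth solution $v(a)$ of
$\det D^2v=1$. Then the forms $A_j$ converge to $G=D^2v$ in $L^1(\nu_{R_j})$ on
smaller tubes.
\end{lemma}

\begin{proof}
The torus averages of $A_j$ converge to $G$ as distributions. With
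\eqref{eq:normalized}, this shows that the integral of
$$
\tr(G^{-1}A_j)-n-\log\det(G^{-1}A_j)
$$
against any nonnegative cutoff in $a$ tends to zero. This expression is the sum
of $t-1-\log t$ over the eigenvalues $t$ of $G^{-1}A_j$, and the assertion
follows.
\end{proof}

\begin{lemma}\label{lem:split}
On $\Gamma^\circ$ one has $|\eps|_G=\sup_\M|\Omega|_\omega$, where the norms are
computed with the same convention. The endomorphism $J^2$ is locally constant in
the coordinate $a$.
\end{lemma}

\begin{proof}
A tube occupies a definite fraction of $D_{LR}$. The first assertion therefore
follows from Lemmas~\ref{lem:goldman} and~\ref{lem:strong}.

The form $G(\Rea z)$ defines a Ricci-flat K\"ahler metric on $U+\ii W$, after
shrinking $U$. The holomorphic two-form $\eps$ has constant norm, so it is
parallel by the Bochner formula. The complex-linear endomorphism
$J^2=(\eps^{-1}G)^2$ is then parallel, hence holomorphic. It depends only on
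$\Rea z$, so it is constant.
\end{proof}

Let $\Gamma'$ be a component of $\Gamma^\circ$, and let $\sigma_l^2$ be the
distinct eigenvalues of $-J^2$ on it, with $\sigma_l>0$. The eigenspaces give a
locally constant decomposition
$$
W=\bigoplus_lW_l,\qquad\dim W_l=n_l=2k_l,\qquad\prod_l\sigma_l^{n_l}=1,
$$
orthogonal for both $G$ and $\eps$. Locally, $v$ is a sum of functions of the
components $a_l$, and $b_l$ depends only on $a_l$. We call the integral
manifolds of $W_l$ the \emph{$l$-leaves}. Define
$$
q_l:\Gamma'\longrightarrow\QT,\qquad q_l(\lambda,\mu):=q(\lambda,\mu/\sigma_l).
$$
This map takes values in the principal stratum and has periods
$a+\ii b/\sigma_l$. Since $(J/\sigma_l)^2=-1$ on $W_l$, it sends each $l$-leaf
onto a complex submanifold, on which $G$ is a K\"ahler metric.

Let $\nabla_l$ and $\Delta_l$ be the gradient and Laplacian along the
$l$-leaves. The block $G_l$ has constant determinant, so
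$\Delta_l=\tr(G_l^{-1}D^2)$, and this operator is symmetric for $m$.

\section{Recovery of the Riemann surface}

\subsection{Cutoff functions}

The metric $G$ is incomplete. The next lemma permits integration by parts.

\begin{lemma}\label{lem:cutoff}
Fix $\Gamma'$, an index $l$, and $s>0$. There are compactly supported Lipschitz
functions $\eta_j:\Gamma'\cap\{\A\leq s\}\to[0,1]$ such that $\eta_j\to1$
pointwise and $\int|\nabla_l\eta_j|^2\,\dd m\to0$.
\end{lemma}

\begin{proof}
For a simple closed curve $\gamma$, put
$L_\gamma(q):=\max_\theta i(\gamma,\lambda(\e^{\ii\theta}q))$. The flat geodesic
representing $\gamma$ realizes all these intersection numbers, so
\begin{equation}\label{eq:L}
\tfrac12\bigl(i(\gamma,\lambda)+i(\gamma,\mu)\bigr)\leq L_\gamma(q)
\leq i(\gamma,\lambda)+i(\gamma,\mu).
\end{equation}
By the remark after Lemma~\ref{lem:compact}, $L_\gamma$ is convex in period
coordinates. It is absolutely homogeneous of degree one under complex scaling
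of the periods. Hence $\log L_\gamma$ is plurisubharmonic on the principal
stratum. Enumerate the simple closed curves and set
$$
\beta_1:=\sum_{j\geq1}2^{-j}\log\bigl(L_{\gamma_j}/|\gamma_j|\bigr).
$$
The convex functions $L_\gamma/|\gamma|$ lie locally between two positive
constants independent of $\gamma$. Thus $\beta_1$ is locally Lipschitz and
plurisubharmonic. Since $\QT$ is Stein and contractible, the complement of the
principal stratum is the zero set of a holomorphic function. Let $\beta_2$ be
the logarithm of its absolute value. We pull both functions back by $q_l$. They
are then subharmonic on the $l$-leaves.

By \eqref{eq:comparable}, we can choose $s'$ and a cutoff $\chi=\chi(v)$ that
equals one on $\{\A\leq s\}$ and is supported in $\{\A<s'\}$. Subtract a
constant so that $\beta_1\leq0$ on $\{\A\leq s'\}$. A pair in $\Gamma$ that does
not fill is either zero or has positive intersection number. In both cases
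\eqref{eq:L} shows that $\beta_1\to-\infty$ near it. By (F1), the set
$\{\A\leq s',\ \beta_1\geq-2j\}$ has relatively compact image in $\QT$. Let
$C_j\geq0$ be an upper bound for $\beta_2$ on it. Define
$$
\eta_j:=\max\Bigl\{0,\ 1+\frac{\beta_1}{j}+\frac{\beta_2-C_j}{j(1+C_j)}\Bigr\}
$$
on this set, and $\eta_j=0$ where $\beta_1<-2j$. These functions are leafwise
subharmonic and have compact support in $\Gamma'\cap\{\A\leq s'\}$. On compact
sets, $\eta_j\to1$ and $\nabla\eta_j\to0$ uniformly.

We have $|\nabla v|^2=D^2v^*(b,b)$, which is the second derivative of the convex
function $t\mapsto v^*(t\mu)$ at $t=1$. Polar coordinates on $\MF$ and the
injectivity in Proposition~\ref{prop:regular} show that $\nabla\chi\in L^2(m)$.
Subharmonicity gives
$$
\int\chi^2|\nabla_l\eta_j|^2
\leq2\int\chi\,|\nabla\chi|\,|\nabla_l\eta_j|.
$$
The integral on the right over a fixed compact set tends to zero. Outside a
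large compact set, $\nabla\chi$ has arbitrarily small $L^2$ norm. The
Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{A homogeneous limit}

\begin{lemma}\label{lem:homogeneous}
There is $v\in\V$ such that $Ja=b$ on $\Gamma^\circ$. For this limit,
$\dd\A=2\,\dd v$ and $\nabla_l\A=2a_l$.
\end{lemma}

\begin{proof}
Start with any $v\in\V$. On $\Gamma^\circ$ we have $\A=\dd v(a)$. Let $\nabla v$
now denote the gradient for $G$, so that $\nabla v=J^{-1}b$. Differentiating,
and using that $\det G_l$ is constant, gives
$$
\nabla\A=a+\nabla v,\qquad
|\nabla\A|^2=4\A+|a-\nabla v|^2,\qquad
\Delta_l\A=2n_l.
$$
Multiply the last equation by $\eta_j^2(s-\A)_+^2$ and integrate over
$\Gamma'$. By Lemma~\ref{lem:cutoff} and Cauchy--Schwarz, the terms containing
$\nabla_l\eta_j$ disappear in the limit. Thus
$$
\int_{\Gamma'}(s-\A)_+|\nabla_l\A|^2\,\dd m=n_l\int_{\Gamma'}(s-\A)_+^2\,\dd m.
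$$
Put $\Theta_v(s):=\int_{\Gamma^\circ}(s-\A)_+^2\,\dd m$. Summing over $l$ and
over the components yields
\begin{equation}\label{eq:monotone}
(n+4)\Theta_v(s)-2s\Theta_v'(s)
=\int_{\Gamma^\circ}(s-\A)_+|a-\nabla v|^2\,\dd m.
\end{equation}
Hence $s^{-k-2}\Theta_v(s)$ is nonincreasing and has a limit at infinity.

Let $v_\infty\in\V$ be a limit of $t_j^{-2}v(t_j\,\cdot)$ with $t_j\to\infty$.
For maximal $\mu$, the minimizer of $v_\infty-i(\cdot,\mu)$ is unique. The
corresponding functions $\A$, regarded as functions of $\mu$, therefore converge
almost everywhere. By \eqref{eq:comparable} and dominated convergence,
$s^{-k-2}\Theta_{v_\infty}(s)$ is constant. Applying \eqref{eq:monotone} to
$v_\infty$ gives $a=\nabla v_\infty$, which proves the lemma.
\end{proof}

For the rest of this section, fix such a limit $v$ and a component $\Gamma'$.

\subsection{A Liouville theorem on the leaves}

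\begin{lemma}\label{lem:liouville}
The composite of $q_l$ with the projection $\QT\to\T$ is constant on every
$l$-leaf.
\end{lemma}

\begin{proof}
By the Bers embedding, $\T$ is a bounded domain. Let $u$ be the pullback to
$\Gamma'$ of the real part of a bounded holomorphic function on $\T$. It
suffices to prove that $\nabla_lu=0$.

Put $\A_l:=\eps(a_l,b_l)=|a_l|_G^2$, and consider the vector fields $\xi=a_l$
and $\zeta=Ja_l/\sigma_l$. They are tangent to the $l$-leaves and generate
complex scaling of $a_l+\ii b_l/\sigma_l$. Since $u$ is pluriharmonic on the
leaves,
\begin{equation}\label{eq:orbit}
(\xi^2+\zeta^2)u=0.
\end{equation}
Both fields have length $\sqrt{\A_l}$ and annihilate $\A-\A_l$. Moreover,
$$
\xi\A_l=2\A_l,\qquad\zeta\A_l=0,\qquad
\operatorname{div}\xi=2k_l,\qquad\operatorname{div}\zeta=0.
$$

Fix a compactly supported function $\chi_0\geq0$ on $\R$. On $\{\A_l>0\}$,
consider
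$$
\dd m':=\A_l^{-k_l}\chi_0(\A-\A_l)\,\dd m,\qquad t:=\log\A_l.
$$
Both fields are divergence-free for $m'$. By Lemma~\ref{lem:cutoff},
$\int\xi(\chi(t))\,\dd m'=0$ for every compactly supported smooth $\chi$. The
image of $m'$ under $t$ is therefore a constant multiple of $\dd t$. Multiply
\eqref{eq:orbit} by $\eta_j^2\chi(t)^2u$, integrate, and let $j\to\infty$. Since
$u$ is bounded,
$$
\int\chi(t)^2|\xi u|^2\,\dd m'\leq C\int_\R\chi'(t)^2\,\dd t.
$$
Letting $\chi$ increase slowly to one gives $\xi u=0$. Thus
$\langle\nabla_l\A,\nabla_lu\rangle=0$.

Now multiply $\Delta_lu=0$ by $\eta_j^2(s-\A)_+u$ and integrate. The term
containing $\nabla_l\A$ vanishes, and Lemma~\ref{lem:cutoff} gives
$\int(s-\A)_+|\nabla_lu|^2\,\dd m=0$ for every $s$.
\end{proof}

\subsection{Exclusion of the splitting}

\begin{lemma}\label{lem:oneblock}
On $\Gamma'$ one has $J^2=-1$.
\end{lemma}

\begin{proof}
Since $\prod\sigma_l^{n_l}=1$, it is enough to show that $W=W_1$. Suppose not,
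and regard $\Gamma'$ as a real submanifold of $\QT$ through $q_1$. At a point
$q\in Q(X)$, let $F\subset W\otimes\C$ be the space of holomorphic
anti-invariant one-forms on $\Sigma$. It consists of the classes $[p/\sqrt q]$
with $p\in Q(X)$. It is Lagrangian, and in period coordinates it is the tangent
space of $Q(X)$. As $q$ varies, these spaces form a holomorphic subbundle of the
flat bundle $W\otimes\C$. Its second fundamental form $\mathrm{II}(w,f)$, with
values in $(W\otimes\C)/F$, is complex linear in the tangent vector $w$.

Let $F_1\subset W_1\otimes\C$ be the tangent space of the $1$-leaf. By
Lemma~\ref{lem:liouville}, $F_1\subset F$. The vector
$Z_1:=a_1+\ii b_1/\sigma_1$ lies in $F_1$, by Lemma~\ref{lem:homogeneous}, and
its derivative in any direction tangent to $\Gamma'$ also lies in $F_1$. Hence
$\mathrm{II}(w,Z_1)=0$ for all $w$ in the complex span of $T\Gamma'$.

For $l\neq1$, the tangent space of the $l$-leaf is
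$\{\xi+\ii J\xi/\sigma_1:\xi\in W_l\}$. Since $\sigma_l\neq\sigma_1$, this space
is totally real and spans $W_l\otimes\C$. The complex span of $T\Gamma'$ is thus
$$
F_1\oplus\bigoplus_{l\neq1}W_l\otimes\C,
$$
which is the $\eps$-orthogonal complement of $F_1$. It contains $F$, because $F$
is isotropic. Therefore $\mathrm{II}(w,Z_1)=0$ for all $w\in F$.

Write $Z_1=[p/\sqrt q]$. Its derivative in the direction $p'\in Q(X)$ is
represented by $-pp'/(2q^{3/2})$. Pairing with $[p''/\sqrt q]$ by residues gives
the Donagi--Markman cubic, and we obtain
\begin{equation}\label{eq:cubic}
\sum_{q(y)=0}\frac{p(y)\,p'(y)\,p''(y)}{(\dd q(y))^2}=0
\qquad\text{for all }p',p''\in Q(X).
\end{equation}

This forces $p$ to vanish at all zeros of $q$. Indeed, if $g\geq3$, then
$\deg K_X^2\geq2g+1$, so the products $p'p''$ span $H^0(K_X^4)$
\cite{Mumford}. This space surjects onto its fibers at the zeros of $q$, since
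$H^1(K_X^2)=0$. If $g=2$, the zeros form two hyperelliptic pairs, and the two
points of a pair contribute equally to \eqref{eq:cubic}. We then take $p'=p''$
vanishing at exactly one pair.

Thus $p$ is a multiple of $q$, and $Z_1$ is a multiple of $a+\ii b/\sigma_1$.
This is impossible at a point where $a_1$ and $a-a_1$ are both nonzero.
\end{proof}

\begin{proposition}\label{prop:asymptotic}
There is $X\in\T$ with $\frac12\Ext_X\in\V$. For this limit, $\Gamma$ contains
$Q(X)$. The metric $\omega$ is hyperk\"ahler, and
\begin{equation}\label{eq:hk}
\omega^2\wedge\Omega^{k-1}=c_k\,\Omega^k\wedge\overline\Omega,
\end{equation}
with the same constant $c_k$ for all normalized tame metrics. Every Hitchin
metric $\omega_Y$ is normalized.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:liouville} and~\ref{lem:oneblock}, $\Gamma'$ is a complex
$k$-dimensional submanifold of a single fiber $Q(X)$. It is open and closed in
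the connected set $Q(X)\setminus\Delta_X$, so it equals this set. There
$\A=\Ext_X$ and $\dd\A=2\,\dd v$. Continuity at the origin gives
$v=\frac12\Ext_X$.

The product of the singular values of $\Omega$ with respect to $A$ is one, by
normalization. Since $J^2=-1$, Lemma~\ref{lem:split} shows that
$\sup|\Omega|_\omega$ is the least value allowed by the arithmetic--geometric
mean inequality. All singular values therefore equal one at every point of $\M$.
This gives \eqref{eq:hk}, as one checks in a unitary frame in which $\Omega$ is
standard. The Bochner formula shows that $\Omega$ is parallel.

Finally, choose $c$ so that $c\,\omega_Y$ is normalized. By (H2), its only limit
is $\frac c2\Ext_Y$. The first assertion gives $c\Ext_Y=\Ext_{Y'}$ for some
$Y'$, and (F1) gives $c=1$.
\end{proof}

\section{Improvement of flatness}

Let $\varphi$ be a normalized tame potential. Define the excess
$$
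E(R,X):=\inf_{c\in\R}\,R^{-2}\fint_{D_R}|\varphi-H_X-c|\,\dd V.
$$
By Proposition~\ref{prop:asymptotic} and (H2), there are $X_0\in\T$ and
$R_j\to\infty$ such that
\begin{equation}\label{eq:start}
E(R_j,X_0)\longrightarrow0.
\end{equation}
Fix holomorphic coordinates near $X_0$ and a small closed ball $\mathcal K$
centered at $X_0$.

\subsection{Decay of the excess}

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,1)$ and $E_0,R_0,C_0>0$ with the following property. If
$X\in\mathcal K$, $R\geq R_0$ and $E(R,X)\leq E_0$, then some $X'$ satisfies
$$
|X'-X|\leq C_0E(R,X),\qquad E(\theta R,X')\leq\tfrac12E(R,X).
$$
\end{lemma}

\begin{proof}
We choose $\theta$ and $C_0$ below, depending only on $\omega$ and $\mathcal K$.
If the lemma fails, it fails along sequences $R_j\to\infty$ and $X_j\to X$ with
$0<E_j:=E(R_j,X_j)\to0$. With the optimal constants $c_j$, put
$$
\psi_j:=\frac{\varphi-H_{X_j}-c_j}{E_jR_j^2}.
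$$
The metrics $\omega$ and $\omega_{X_j}$ have the same volume form. By the
arithmetic--geometric mean inequality, $\psi_j$ is subharmonic for
$\omega_{X_j}$ and superharmonic for $\omega$. Apply \eqref{eq:mean} to both
metrics, and then the Caccioppoli inequality for $\omega_{X_j}$. There are
$r_0,C_1>0$, independent of the sequences, such that
\begin{equation}\label{eq:psi}
\sup_{D_{r_0R_j}}|\psi_j|\leq C_1,\qquad
\fint_{D_{r_0R_j}}|\nabla\psi_j|^2_{\omega_{X_j}}\,\dd V\leq C_1R_j^{-2}.
\end{equation}
By (H2), $D_{r_0R_j}$ contains $\{\|h_X\|\leq r_1R_j^2\}$ for a uniform $r_1>0$
and large $j$.

Consider a tube over a small open subset of
$\{\|q\|<r_1\}\setminus\Delta_X$. On it, the functions $H_{X_j}/(2R_j^2)$
converge to $\frac12\Ext_X$ by (H2) and (H4). Since $E_j\to0$ and the constants
$c_j/R_j^2$ are bounded, $\varphi/(2R_j^2)$ converges, along a subsequence, to
the same function plus a constant. By Proposition~\ref{prop:asymptotic}, the
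Hessian $G$ of $\frac12\Ext_X$ is smooth with determinant one, and $J$ is, up to
sign, the complex structure of $Q(X)$. Lemma~\ref{lem:strong} shows that the
coefficients of both $\omega$ and $\omega_{X_j}$ converge to those of $G$ in
$L^1$.

By \eqref{eq:psi} and Cauchy--Schwarz, the mean of the Euclidean gradient
$|\nabla_z\psi_j|$ is $O(R_j^{-1})$. The functions $\psi_j$ are thus bounded in
$W^{1,1}$ in the variables $(a,\operatorname{Im}z)$, and their derivatives along
the tori tend to zero. A subsequence converges in $L^1$ to a function $\psi(a)$
with $|\psi|\leq C_1$.

Subtracting the two instances of \eqref{eq:hk} gives
$$
\partial\bar\partial\psi_j\wedge(\omega+\omega_{X_j})\wedge\Omega^{k-1}=0.
$$
Test this against $\chi(a)$ times a constant $(0,n-2)$-form, and move both
derivatives onto $\chi$. The functions $\psi_j$ are bounded and the coefficients
converge in $L^1$, so we may pass to the limit. The result is that
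$D^2\psi\,\eps^{-1}G=D^2\psi\,J$ is symmetric, in the sense of distributions.
Since $J=\dd b/\dd a$, this says that $\dd(\dd\psi\circ J)=0$. Hence $\psi$ is
pluriharmonic.

Using countably many tubes, we obtain a bounded pluriharmonic function on
$\{\|q\|<r_1\}\setminus\Delta_X$. It extends across $\Delta_X$. Near the origin,
$$
\psi(q)=\psi(0)+\Rea L(q)+O(\|q\|^2),
$$
where $L$ is complex linear. Both $L$ and the error are bounded in terms of
$C_1$ and $r_1$. By (H4), there is a vector $\xi$ with $|\xi|\leq C_0$ such
that, for $X_j':=X_j+E_j\xi$,
$$
\frac{H_{X_j'}-H_{X_j}}{E_jR_j^2}-\Rea L\bigl(h_X/R_j^2\bigr)\longrightarrow0
\quad\text{uniformly on }D_{R_j}.
$$
On $D_{\theta R_j}$ we have $\|h_X\|\leq C\theta^2R_j^2$. The part of this set
outside finitely many tubes has arbitrarily small $\nu_{R_j}$-measure, by (H1).
For small fixed $\theta$, it follows that
$$
\limsup_{j\to\infty}\frac{E(\theta R_j,X_j')}{E_j}\leq\theta^{-2}\cdot C\theta^4.
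$$
Choosing $\theta$ with $C\theta^2<\frac12$ gives a contradiction.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale $\omega$ so that it is normalized. Start from $(R_j,X_0)$ as in
\eqref{eq:start}, and apply Lemma~\ref{lem:decay} repeatedly until the radius
lies in $[\theta R_0,R_0)$. The excess is halved at each step. The surface
therefore moves by at most $2C_0E(R_j,X_0)$ in total, and it remains in
$\mathcal K$ for large $j$.

We obtain $X_j\to X_0$ such that the distance of $\varphi-H_{X_j}$ from the
constants in $L^1(D_{\theta R_0})$ tends to zero. Thus $\varphi-H_{X_0}$ is
constant on $D_{\theta R_0}$. Since $R_0$ can be taken arbitrarily large, it is
constant on $\M$.

For uniqueness, suppose that $c\,\omega_X=c'\omega_Y$. Comparing volume forms
gives $c=c'$, so $H_X-H_Y$ is pluriharmonic. Its torus averages are affine.
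Hence $\Ext_X-\Ext_Y$ is affine in every period chart. It is also homogeneous of
degree two, so it vanishes, and $X=Y$ by (F1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:teich}]
By Theorem~\ref{thm:main}, it suffices to show that
$$
\limsup_{\rho\to\infty}H_Y/H_X=\e^{2d_\T(X,Y)}.
$$
Changing the conformal structure from $X$ to $Y$ by the Teichm\"uller map
multiplies the energy of any map by at most $\e^{2d_\T(X,Y)}$. This gives the
upper bound. By (H2) and Lemma~\ref{lem:independent}, the upper limit is at
least $\sup\Ext_Y/\Ext_X$. Kerckhoff's formula gives the lower bound.
\end{proof}

\end{document}
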